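\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hyp}[theorem]{Hypothesis}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\CD}{\mathcal{D}}

\title{On the Zilber--Pink conjecture for curves in $Y(1)^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the points of a non-modular curve in $Y(1)^2$ at which the two elliptic curves are isogenous. Evaluating $G$-functions simultaneously at several Galois conjugates of such a point, we bound the degree $N$ of the isogeny polynomially in terms of the degree of the point and the largest prime factor of $N$. No condition is imposed on the degrees of the curve or on its points at the boundary.

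As an application, we reduce the Zilber--Pink conjecture for all curves in $Y(1)^n$ over $\Qb$, for every $n$, to a bound for rational isogenies of prime degree that is polynomial in the degree of the ground field. Such a bound has recently been announced by Alp\"oge. Granting it, the conjecture follows.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Let $Z\subset Y(1)^n$ be an irreducible curve over $\Qb$ that lies in no proper special subvariety. According to the Zilber--Pink conjecture, $Z$ meets the union of the special subvarieties of codimension at least two in a finite set. Habegger and Pila \cite{hp12} proved this for the special subvarieties on which some coordinate is constant. What remains are the points $s\in Z$ satisfying two modular relations
\begin{equation}\label{eq:tworelations}
\Phi_N(s_{i_1},s_{i_2})=\Phi_{N'}(s_{i_3},s_{i_4})=0,
\end{equation}
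where $\{i_1,i_2\}$ and $\{i_3,i_4\}$ are distinct two-element sets and none of the coordinates involved is a singular modulus.

By o-minimal point counting, there are finitely many such points as soon as $N$ and $N'$ are bounded by a power of $[\Q(s):\Q]$. Habegger and Pila obtained this bound for asymmetric curves. The $G$-functions method of Bombieri \cite{bombg} and Andr\'e \cite{andre} has since given it under conditions at the boundary. Daw and Orr \cite{daworr} treated curves whose closure contains $(\infty,\ldots,\infty)$, and further boundary points of special type were treated by Papas \cite{papasbeyond} and by Daw, Orr and Papas \cite{dop}. Very recently Papas \cite{papas3} proved the conjecture for all curves in $Y(1)^3$.

For $n\geq4$ the two pairs in \eqref{eq:tworelations} may be disjoint, and the conjecture is open. In this paper we treat each of the two relations separately, for an arbitrary curve. Our bounds involve the prime factors of $N$ and $N'$. They therefore fall short of an unconditional proof of the conjecture. They do give the conjecture in full when combined with an explicit form of Serre uniformity that was announced this month.

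\subsection{Height bounds for isogeny points}

Call an irreducible curve $C\subset Y(1)^2$ over $\Qb$ \emph{generic} if neither coordinate is constant on $C$ and no modular polynomial $\Phi_N$ vanishes on $C$. An \emph{isogeny point of level $N$} is a point $s=(j_1,j_2)\in C(\Qb)$ such that $\Phi_N(j_1,j_2)=0$ and $j_1$ is not a singular modulus. We write $d(s):=[\Q(s):\Q]$.

\begin{theorem}\label{mainheight}
Let $C\subset Y(1)^2$ be a generic curve. There exist an integer $k\geq2$ and a constant $c>0$ with the following property. If $s\in C$ is an isogeny point of level $N$, and $M$ is a divisor of $N$ having at least $k$ positive divisors, then
$$
\max\{h(s),N\}\leq\bigl(d(s)M\bigr)^{c}.
$$
\end{theorem}

Let $P(N)$ denote the largest prime factor of $N$, with $P(1):=1$.

\begin{cor}\label{mainorbits}
Let $C\subset Y(1)^2$ be a generic curve. There exists $c>0$ such that every isogeny point $s\in C$ of level $N$ satisfies
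$$
N\leq\bigl(2\,d(s)P(N)\bigr)^{c}.
$$
\end{cor}

\subsection{Applications to Zilber--Pink}

Corollary \ref{mainorbits} has the following unconditional consequence.

\begin{theorem}\label{mainfinite}
Let $Z\subset Y(1)^n$ be an irreducible curve over $\Qb$ that lies in no proper special subvariety, and let $\kappa>0$. Only finitely many $s\in Z(\Qb)$ satisfy \eqref{eq:tworelations} for some $N,N'$ with $P(NN')\leq(2\,d(s))^{\kappa}$.
\end{theorem}

The condition on $P(NN')$ is automatic under the following statement about elliptic curves.

\begin{hyp}\label{hypothesis}
There exists $\kappa>0$ such that, whenever an elliptic curve without complex multiplication over a number field $F$ admits an $F$-rational isogeny of prime degree $p$, one has $p\leq(2[F:\Q])^{\kappa}$.
\end{hyp}

On 7 December 2026 Alp\"oge announced proofs, obtained with a colleague, of several conjectures in Diophantine geometry. We rely on the account in \cite[\S1.4]{turcas}. One of the announced statements is that the mod $p$ Galois image of an elliptic curve without complex multiplication over a field of degree $d$ contains $\SL_2(\mathbb{F}_p)$ for every prime $p>2^{2^{2^{20}}}d^4$. This implies Hypothesis \ref{hypothesis}. The announcement does not include proofs, and we have not verified this statement. We therefore keep it as a hypothesis, which is used only in the next theorem.

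\begin{theorem}\label{mainzp}
Assume Hypothesis \ref{hypothesis}. Then the following hold.
\begin{enumerate}
\item For every generic curve $C\subset Y(1)^2$ there exists $c>0$ such that $N\leq(2\,d(s))^c$ for all isogeny points $s\in C$ of level $N$.
\item The Zilber--Pink conjecture holds for every irreducible curve in $Y(1)^n$ defined over $\Qb$, for every $n$.
\end{enumerate}
\end{theorem}

The hypothesis bounds each prime factor of $N$, but says nothing about the number of these factors or their exponents. Controlling these is the role of Theorem \ref{mainheight}. Since $d(s)$ is not known to be bounded, a bound for $p$ with unspecified dependence on $[F:\Q]$, such as the one deduced from the Bombieri--Lang conjecture in \cite{turcas}, would not be enough.

\subsection{The method}

The height of $j_1$ measures the proximity of $s$ to the points of the closure of $C$ with $j_1=\infty$. If $M\mid N$, then $j_1$ lifts to $X_0(M)$ without extension of its field of definition, and each Galois orbit of cusps receives a definite share of the height. This is an instance of Weil's decomposition theorem \cite{bombdecomp}, which also underlies the use of Runge's method on modular curves by Bilu and Parent \cite{biluparent}. The equation of $C$ shows that the places outside a fixed finite set account for only boundedly many orbits. So if $M$ has many divisors, then many conjugates of $s$ are very close to a single boundary point at a single place.

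We show that this cannot happen when the height is large. At each of these conjugates the isogeny carries the vanishing cycle to an integral cycle, as in \cite{andre,daworr}. This expresses a linear form in values of $G$-functions through the periods of the fiber at the boundary. In \cite{papasbeyond,dop} such periods are removed by using endomorphisms of that fiber. In general there are none, and we remove the periods by combining three conjugates.

The use of several conjugates of one algebraic point goes back to Wirsing \cite{wirsing}. The resulting relation involves three different arguments and holds at one place only, so the Andr\'e--Bombieri Hasse principle does not apply. We replace it by Proposition \ref{fewpoints}. Its proof regards the coefficients of the relation as additional coordinates and constructs an auxiliary polynomial that vanishes to high order along a formal hypersurface, in the spirit of Corvaja and Zannier \cite{cz}.

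\subsection{Notation}

We write $h$ for the absolute logarithmic Weil height. The height of a polynomial is that of the affine vector of its coefficients. For a place $p\leq\infty$ of $\Q$, we write $\CC_p$ for the completed algebraic closure of $\Q_p$, so that $\CC_\infty=\CC$. Thus, for $x$ in a number field $F$,
$$
h(x)=\frac1{[F:\Q]}\sum_{p\leq\infty}\ \sum_{\iota:F\to\CC_p}\log^+|\iota x|.
$$
The letter $c$ denotes a positive constant that may change between occurrences.

\section{$G$-functions and isogenies}\label{section:gfunctions}

For $\lambda\neq0,1$, let $E_\lambda$ be the curve $y^2=x(x-1)(x-\lambda)$ and let $j(\lambda)$ be its $j$-invariant. We identify $H^1_{dR}(E_\lambda)$ with column vectors by means of the basis $\omega=dx/y$, $\eta=x\,dx/y$. The cup product is then a constant multiple of the determinant. The horizontal sections of the Gauss--Manin connection are the solutions of a system
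\begin{equation}\label{eq:system}
e'=A(\lambda)e,\qquad \lambda(1-\lambda)A\in M_2(\Q[\lambda]),\qquad \tr A=0.
\end{equation}

For $\beta\in\Qb\setminus\{1\}$ we fix a solution $e_\beta\in\Q(\beta)[[\lambda-\beta]]^2$ with $e_\beta(\beta)\neq0$. If $\beta\neq0$, we take $e_\beta(\beta)=(1,0)^T$. If $\beta=0$, the power series solutions form a line, spanned over $\CC$ by the class dual to the vanishing cycle. We normalize $e_0$ so that its second entry is ${}_2F_1(\frac12,\frac12;1;\lambda)$.

The entries of $e_\beta$ are $G$-functions \cite{andre}. We need only two consequences of this. They have positive radius of convergence at every place, and their Taylor polynomials of degree $T$ have height $O(T^2)$.

For an isogeny $\varphi:E_{\lambda'}\to E_\lambda$ of degree $N$, we write $[\varphi]$ for the matrix of $\varphi^*$ on de Rham cohomology. Its determinant is $N$.

\subsection{The height of an isogeny}

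\begin{lemma}\label{isogenyheight}
Let $\lambda,\lambda'\in\Qb\setminus\{0,1\}$ and let $\varphi:E_{\lambda'}\to E_\lambda$ be an isogeny of degree $N$ between curves without complex multiplication. The entries of $[\varphi]$ lie in an extension of $\Q(\lambda,\lambda')$ of degree at most $2$. Their heights are at most $c\,(h(\lambda')+\log 2N)$, with $c$ absolute.
\end{lemma}

\begin{proof}
The first assertion holds because $\pm\varphi$ are the only isogenies of degree $N$ between the two curves.

Write $E_{\lambda'}$ as $y^2=x^3+a_2x^2+a_4x$, and let $Q$ be a nonzero $N$-torsion point. At every place we have
$$
|x(Q)|\leq c_N\max\{|a_2|,|a_4|^{1/2}\},
$$
where $c_N=|N|^{-2}$ at finite places and $c_N=O(N^2)$ at archimedean places. At finite places this holds because the square of the $N$-th division polynomial is weighted homogeneous over $\Z$ with leading coefficient $N^2$. At an archimedean place, rescale so that the maximum is $1$. Then $x$ is comparable to $z^{-2}$, where $z$ is the elliptic logarithm, on a disc $|z|<c$ of absolute radius. In particular all nonzero periods have absolute value at least $c$, and the bound follows.

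Hence the sums $\sigma_i:=\sum_{0\neq Q\in\ker\varphi}x(Q)^i$, for $i=1,2,3$, have height $O(h(\lambda')+\log2N)$. By V\'elu's formulas \cite{velu}, the quotient by $\ker\varphi$ has a model $Y^2=X^3+a_2X^2+A_4X+A_6$ with
$$
X=x+\sum_{0\neq Q\in\ker\varphi}\bigl(x(\,\cdot+Q)-x(Q)\bigr),\qquad \frac{dX}{Y}=\omega,
$$
where $A_4$ and $A_6$ are fixed polynomials in $a_2,a_4,N,\sigma_1,\sigma_2,\sigma_3$.

Write $\varphi^*\omega=u\omega$. Then $X=u^2\varphi^*x+b$ for some $b$. Both $b$ and $b+u^2$ are roots of the cubic in $X$, so $b$ and $u$ satisfy the required height bound. Translations act trivially on cohomology, so the class of $X\omega$ is $N\eta-\sigma_1\omega$. Therefore $\varphi^*\eta=u^{-1}(N\eta-(\sigma_1+b)\omega)$.
\end{proof}

\subsection{Period relations near the boundary}

\begin{lemma}\label{periodrelation}
Fix $p\leq\infty$, an embedding $\Qb\subset\CC_p$, and $\beta\in\Qb\setminus\{1\}$. There exist $\rho,c>0$ and $\varpi_1,\varpi_2\in\CC_p$ with the following property. If $\lambda,\lambda'\in\Qb\setminus\{0,1\}$ satisfy $|\lambda|,|\lambda'-\beta|<\rho$, and $\varphi:E_{\lambda'}\to E_\lambda$ is an isogeny of degree $N$, then
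$$
\det\bigl(e_\beta(\lambda'),[\varphi]e_0(\lambda)\bigr)=m_1\varpi_1+m_2\varpi_2
$$
for some integers $m_1,m_2$ of absolute value at most $cN$.
\end{lemma}

\begin{proof}
Since $\tr A=0$, the determinant of any two horizontal sections is constant.

\textit{Case 1:} $p=\infty$. The section $e_0$ is a constant multiple of the integral class $\gamma$ dual to the vanishing cycle, and the Hodge norm of $\gamma(\lambda)$ is bounded near $0$. Thus $\varphi^*\gamma(\lambda)$ is an integral class of Hodge norm $O(\sqrt N)$. If $\beta\neq0$, its coordinates in a fixed horizontal integral basis near $\beta$ are integers of size $O(\sqrt N)$, and we pair this basis with $e_\beta$. If $\beta=0$, the determinant is a fixed constant times the intersection number of $\gamma(\lambda')$ and $\varphi^*\gamma(\lambda)$. This number is an integer of size $O(\sqrt N)$.

\textit{Case 2:} $p<\infty$. We use Tate uniformization, as in \cite{daworr}. For small $\lambda$ we have $|j(\lambda)|>1$, and hence $|j(\lambda')|>1$. If $\beta\neq0$ and $|j(\beta)|\leq1$, there is therefore nothing to prove.

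Otherwise, over small discs around $0$ and $\beta$, with the point $0$ removed, the Legendre family is a pullback of the Tate curve. Indeed, the two families differ by the quadratic twist by an invertible function on the full disc, and this function is a square on a smaller disc. The de Rham cohomology of the Tate curve has a basis $\omega_{\rm can},\eta_{\rm can}$ with cup product $1$, in which $\nabla(q\frac{d}{dq})$ sends $\omega_{\rm can}$ to $\eta_{\rm can}$ and $\eta_{\rm can}$ to $0$; see \cite[Appendix 1]{katz}. In particular, $e_0$ is a constant multiple of $\eta_{\rm can}$.

The isogeny $\varphi:\CC_p^\times/q'^{\Z}\to\CC_p^\times/q^{\Z}$ is induced by $z\mapsto z^a$, where $q'^a=q^b$ and $ab=N$. It extends along a branch of the curve $q'^a=q^b$, so $\varphi^*$ preserves the line of horizontal sections spanned by $\eta_{\rm can}$. As $\varphi^*\omega_{\rm can}=a\,\omega_{\rm can}$, we get $\varphi^*\eta_{\rm can}=b\,\eta_{\rm can}$. The determinant is thus $b$ times a fixed constant.
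\end{proof}

\section{Functional independence}\label{section:independence}

Let $W$ be an irreducible complex variety. Call two non-constant rational functions on $W$ \emph{equivalent} if they satisfy a modular equation. Suppose that non-isotrivial elliptic schemes over an open subset of $W$ have $j$-invariants falling into $m$ equivalence classes. Then the identity component of their joint algebraic monodromy group is $\SL_2^m$, and it acts on the cohomology of each scheme through the factor attached to its class. This standard fact follows from Andr\'e's normality theorem \cite[Theorem 1]{andremt}: the monodromy group is normal in the derived generic Mumford--Tate group $\SL_2^m$ and surjects onto each factor.

The next proof uses the Schwarzian derivative to bound the number of points in a transcendental isogeny class, as do Freitag and Scanlon \cite{fs}.

\begin{lemma}\label{forest}
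Let $C\subset Y(1)^2$ be a generic curve. There is an integer $r=r(C)\geq3$ with the following property. Let $\lambda_i,\lambda_i'$, for $1\leq i\leq r$, be non-constant rational functions on an irreducible complex variety $W$, such that the maps $x_i:=(j(\lambda_i),j(\lambda_i'))$ take values in $C$ and are pairwise distinct. Then, after renumbering, every orbit of the action
$$
(Z_i)_{1\leq i\leq3}\longmapsto(g_i'Z_ig_i^{-1})_{1\leq i\leq3}
$$
of monodromy on $\SL_2(\CC)^3$ is Zariski dense. Here $g_i$ and $g_i'$ are the monodromy matrices of $H^1_{dR}(E_{\lambda_i})$ and $H^1_{dR}(E_{\lambda'_i})$ along the same loop.
\end{lemma}

\begin{proof}
Locally on $C$, write the two coordinates as the $j$-invariants of the lattices $\Z+\Z\tau_1$ and $\Z+\Z\tau_2$. The Schwarzian derivative $\{\tau,j\}$ is a rational function of $j$. Hence $\mathfrak q:=\{\tau_2,\tau_1\}\,d\tau_1^2$ is a rational quadratic differential on $C$. It is nonzero. Otherwise $\tau_2$ would be a M\"obius transform of $\tau_1$, whereas the monodromy of $C$ is dense in $\SL_2^2$.

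Choose locally $z$ with $dz^2=\mathfrak q$. Analytic continuation replaces $z$ by $\pm z+\text{const}$, and $I:=\{\tau_1,z\}$ is a rational function on $C$. If $I$ were constant, then $\tau_1$ would be a M\"obius transform of $z$ or of some $\exp(az)$, and its monodromy would be solvable. Thus $I$ is non-constant. Set $r:=6\deg I+1$.

Form a graph whose vertices are the equivalence classes of the coordinates of the $x_i$, with one edge for each $i$, directed from the class of $j(\lambda_i)$ to that of $j(\lambda_i')$. It has no loops, since $C$ is generic. Suppose that the edges $i$ and $l$ have the same source and the same target. Then $\tau_1\circ x_l$ and $\tau_2\circ x_l$ are M\"obius transforms of $\tau_1\circ x_i$ and $\tau_2\circ x_i$ respectively. It follows that $x_i^*\mathfrak q=x_l^*\mathfrak q$ and $I\circ x_i=I\circ x_l$. So at most $2\deg I$ edges join any two vertices.

There are therefore four edges joining four different pairs of vertices, and three of these contain no cycle. Number them $1,2,3$. The product of one copy of $\SL_2$ for each vertex acts transitively on the product of the three copies attached to these edges, as one sees by removing one leaf at a time. The description of the monodromy group above completes the proof.
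\end{proof}

\section{Isogeny points close to the boundary}\label{section:few}

In this section we prove the following.

\begin{prop}\label{fewpoints}
Let $C\subset Y(1)^2$ be a generic curve and let $r=r(C)$. Fix $p\leq\infty$, an embedding $\Qb\subset\CC_p$, and $\beta\in\Qb\setminus\{1\}$. There exists $c>0$ with the following property.

Let $\Lambda\geq2$ and $H\geq1$. Let $\lambda_i,\lambda_i'\in\Qb\setminus\{0,1\}$, for $1\leq i\leq r$, have degree at most $\Lambda$ and height at most $H$. Assume that:
\begin{enumerate}
\item the points $(j(\lambda_i),j(\lambda_i'))$ are distinct isogeny points of $C$ of the same level $N$, and $\log N\leq\Lambda$;
\item $\max\{|\lambda_i|,|\lambda_i'-\beta|\}\leq\exp(-H/\Lambda)$ for every $i$.
\end{enumerate}
Then $H\leq\Lambda^c$.
\end{prop}

Suppose that this fails. Then there is a sequence of such data along which
\begin{equation}\label{eq:large}
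\log H/\log\Lambda\longrightarrow\infty.
\end{equation}
We suppress the index of the sequence. Implied constants are independent of the index, assertions are made for all sufficiently large indices, and we pass to subsequences freely. By \eqref{eq:large}, every quantity of size $\Lambda^{O(1)}$ is $o(H/\Lambda)$.

Fix a number field $K$ that contains $\beta$ and over which $C$ is defined. Set $n:=2r$ and
$$
\xi:=(\lambda_1,\lambda_1'-\beta,\ldots,\lambda_r,\lambda_r'-\beta)\in\Qb^n.
$$
Write $t=(t_1,\ldots,t_n)$ for the coordinates on $\mathbb A^n$.

\subsection{Small polynomials}

A sequence of polynomials over $K$ is called \emph{small} if their degrees and heights are $\Lambda^{O(1)}$. Sums and products of $\Lambda^{O(1)}$ uniformly small polynomials are small. So are determinants of size $\Lambda^{O(1)}$ with uniformly small entries, and hence resultants and the solutions given by Cramer's rule. By Gelfond's inequality, a factor of a nonzero small polynomial is small once one of its coefficients is normalized to be $1$.

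The following form of Noether normalization produces a variety that records the small relations satisfied by $\xi$. To speak of complex varieties, we also fix an embedding of $\Qb$ in $\CC$.

\begin{lemma}\label{germ}
After passing to a subsequence, there exist an integer $w\geq0$, small linear forms $\ell_1,\ldots,\ell_w\in\Z[t]$, and small polynomials $G_m\in K[y_1,\ldots,y_w,t_m]$, monic in $t_m$, for $1\leq m\leq n$, with the following properties. Put $\zeta:=(\ell(\xi),\xi)\in\Qb^{w+n}$.
\begin{enumerate}
\item We have $G_m(\zeta)=0$ and $\frac{\partial G_m}{\partial t_m}(\zeta)\neq0$ for every $m$. Thus $\zeta$ lies on a unique irreducible component $W$ of the complex variety $G_1=\cdots=G_n=0$, and $y_1,\ldots,y_w$ are local coordinates on $W$ at $\zeta$.
\item Every small polynomial in $K[y,t]$ that vanishes at $\zeta$ vanishes on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $w$ minimal such that, on some subsequence, there are small forms $\ell_i$ and small monic $G_m$ with $G_m(\zeta)=0$. The value $w=n$ is admissible.

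We claim that no nonzero small $f\in K[y]$ vanishes at $\ell(\xi)$. Suppose that one does, on a subsequence. After replacing $y_i$ by $y_i-b_iy_w$ for $i<w$, with suitable integers $0\leq b_i\leq\deg f$, and rescaling, we may assume that $f$ is monic in $y_w$. The resultant of $f$ and $G_m$ with respect to $y_w$ is then small, is monic in $t_m$ up to sign, and vanishes at $\zeta$. This contradicts the minimality of $w$.

Replace each $G_m$ by a monic irreducible factor vanishing at $\zeta$. Its discriminant with respect to $t_m$ is a nonzero small element of $K[y]$, so the claim gives (1).

Now let $f\in K[y,t]$ be small with $f(\zeta)=0$. The ring $K[y,t]/(G_1,\ldots,G_n)$ is a free $K[y]$-module of rank $\Lambda^{O(1)}$. The characteristic polynomial of multiplication by $f$ on it is small. Write it as $X^a\chi(y,X)$ with $\chi(y,0)\neq0$. By the claim, $\chi(y,f)$ does not vanish at $\zeta$. Since $f^a\chi(y,f)$ vanishes on $W$, so does $f$.
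\end{proof}

\subsection{The relation}\label{section:relation}

Consider the functions $\Lambda_i:=t_{2i-1}$ and $\Lambda_i':=t_{2i}+\beta$ on $W$, whose values at $\zeta$ are $\lambda_i$ and $\lambda_i'$. By Lemma \ref{germ}(2), the maps $(j(\Lambda_i),j(\Lambda_i'))$ take values in $C$. They are pairwise distinct, because their values at $\zeta$ are.

They are also non-constant. Indeed, if $\Lambda_i$ were constant on $W$, then $\lambda_i$ would be a root of the small monic polynomial $G_{2i-1}(0,t_{2i-1})$, and so $h(\lambda_i)=\Lambda^{O(1)}$. But assumption (2) and Liouville's inequality give $h(\lambda_i)\geq H/\Lambda^2$, contrary to \eqref{eq:large}. Since $C$ is generic, $\Lambda_i'$ is non-constant as well. We may therefore renumber so that the conclusion of Lemma \ref{forest} holds on $W$.

For $i=1,2,3$, let $\varphi_i:E_{\lambda_i'}\to E_{\lambda_i}$ be an isogeny of degree $N$, and set
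$$
\mathbf z:=\bigl(N^{-1/2}[\varphi_i]\bigr)_{1\leq i\leq3}\in\SL_2(\Qb)^3.
$$
By Lemma \ref{isogenyheight}, there is a constant $c_0$ such that the coordinates of $(\zeta,\mathbf z)$ have height at most $c_0H$ and generate, together with $K$, a field of degree at most $\Lambda^{c_0}$. Moreover, every coordinate of $\zeta$ has absolute value at most $\exp(-H/2\Lambda)$ in $\CC_p$.

Lemma \ref{periodrelation} attaches to each $\varphi_i$ a vector in $\Z^2$ of size $O(N)$. These three vectors satisfy a linear relation with integer coefficients $b_1,b_2,b_3$, not all zero, of size $O(N^2)$. Let $R$ be the coordinate ring of $\SL_2^3$ over $K$, with universal matrices $Z_1,Z_2,Z_3$, and define
$$
\Theta:=\sum_{i=1}^3b_i\det\bigl(e_\beta(\Lambda_i'),Z_i\,e_0(\Lambda_i)\bigr)\in K[[t]]\otimes R.
$$
Then
\begin{equation}\label{eq:relation}
\Theta(\xi,\mathbf z)=0\quad\text{in }\CC_p.
\end{equation}
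The element $\Theta$ is linear in the entries of the $Z_i$, and its value at $t=0$ is a nonzero element of $R$. Its truncations in degree $\Lambda^{O(1)}$ are small.

We next record the derivations under which $\Theta$ is constant. For $1\leq l\leq w$, define $\partial_l$ by
$$
\partial_ly_i=\delta_{il},\qquad
\partial_lt_m=-\frac{\partial G_m/\partial y_l}{\partial G_m/\partial t_m},
$$
$$
\partial_lZ_i=(\partial_l\Lambda_i')A(\Lambda_i')Z_i-(\partial_l\Lambda_i)Z_iA(\Lambda_i).
$$
Put
$$
J:=\prod_{m=1}^n\frac{\partial G_m}{\partial t_m}\cdot\prod_{i=1}^3\Lambda_i(1-\Lambda_i)\Lambda_i'(1-\Lambda_i'),\qquad \CD_l:=J\partial_l.
$$
Then $J(\zeta)\neq0$. By \eqref{eq:system}, each $\CD_l$ is a derivation of $K[y,t]\otimes R$ with small coefficients. It does not increase the degree in the $Z_i$, and
\begin{equation}\label{eq:constants}
\CD_l\Theta=0,\qquad\CD_lG_m=0.
\end{equation}
Fix an integer $\delta=\Lambda^{O(1)}$ bounding the degrees of the $G_m$ and of the coefficients of the $\CD_l$.

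\subsection{The auxiliary polynomial}

Let $R_D\subset R$ be the image of the polynomials of degree at most $D$, and let $\mu_D:=\dim R_D$. We use the basis of $R_D$ formed by the monomials not divisible by the product of the diagonal entries of any $Z_i$. Since $\mu_D$ is eventually a polynomial in $D$, we have
\begin{equation}\label{eq:hilbert}
\mu_D-\mu_{D-1}\leq c\,\mu_D/D.
\end{equation}

\begin{lemma}\label{auxiliary}
There exist $D=\Lambda^{O(1)}$ and a nonzero small $F\in K[y]\otimes R_D$ such that $(\CD F)(\zeta,\mathbf z)=0$ for every composition $\CD$ of at most $\mu_D$ of the derivations $\CD_l$.
\end{lemma}

\begin{proof}
Let $B:=\lceil\Lambda^{c_1}\rceil$, where $c_1$ is a large constant depending only on $c_0$ and $r$. We choose $D$ below, and set
$$
L:=D+\delta\mu_D,\qquad T:=BL.
$$

Since $R$ is a domain, multiplication by $\Theta|_{t=0}$ maps $R_{D-1}$ injectively into $R_D$. Let $Q$ be a complement of the image that is spanned by basis elements. By Nakayama's lemma,
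$$
K[[y,t]]\otimes R_D=\Theta\cdot\bigl(K[[y,t]]\otimes R_{D-1}\bigr)\oplus\bigl(K[[y,t]]\otimes Q\bigr).
$$
For $F\in K[y]\otimes R_D$ of degree at most $L$ in $y$, write accordingly $F=\Theta U+V$. Let $U_T$ and $V_T$ be the parts of $U$ and $V$ of degree less than $T$ in $(y,t)$. We impose the linear condition
\begin{equation}\label{eq:condition}
V_T\in(G_1,\ldots,G_n)\otimes Q.
\end{equation}

After division by the monic polynomials $G_m$, a polynomial of degree less than $T$ leaves a remainder of degree less than $\delta$ in each $t_m$ and at most $\delta T$ in $y$. By \eqref{eq:hilbert}, condition \eqref{eq:condition} therefore amounts to at most
$$
c\,\mu_DD^{-1}\delta^n(2\delta B)^wL^w
$$
equations. There are at least $\mu_DL^w/w!$ unknowns. Take for $D$ the least integer exceeding $c\,w!\,\delta^n(2\delta B)^w$. Then there is a solution $F\neq0$.

The parameters $D,\mu_D,L,T$ are all $\Lambda^{O(1)}$. The maps $F\mapsto U_T$ and $F\mapsto V_T$ are obtained by inverting, to order $T$, a matrix of size $\mu_D$ whose truncated entries are small. Hence the equations have coefficients of height $\Lambda^{O(1)}$. By Cramer's rule we may take $F$, $U_T$ and $V_T$ to be small.

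Let $\CD$ be as in the statement, and put $\Psi:=F-\Theta U_T-V_T$. By \eqref{eq:constants},
\begin{equation}\label{eq:psi}
\CD\Psi=\CD F-\Theta\,\CD U_T-\CD V_T,
\end{equation}
and $\CD V_T$ lies in the ideal generated by the $G_m$. It follows from \eqref{eq:relation} that
$$
\alpha:=(\CD F)(\zeta,\mathbf z)=(\CD\Psi)(\zeta,\mathbf z).
$$
The series $(\CD\Psi)(\,\cdot\,,\mathbf z)$ vanishes at the origin to order at least $T-\mu_D\geq(B-1)L$. By \eqref{eq:psi}, on a polydisc of fixed radius in $\CC_p^{w+n}$ the logarithm of its absolute value is at most $c_0\Lambda^{c_0}DH+\Lambda^{O(1)}$. The Schwarz lemma gives
$$
\log|\alpha|\leq-\frac{(B-1)LH}{3\Lambda}+c_0\Lambda^{c_0}LH+\Lambda^{O(1)}.
$$

On the other hand, $\CD F$ is a small polynomial of total degree at most $2L$. If $\alpha\neq0$, Liouville's inequality gives
$$
\log|\alpha|\geq-c_2\Lambda^{c_0}LH-\Lambda^{O(1)},
$$
where $c_2$ depends only on $c_0$ and $r$. For $c_1$ large, the two inequalities contradict \eqref{eq:large}. Hence $\alpha=0$.
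\end{proof}

\begin{proof}[Proof of Proposition \ref{fewpoints}]
Let $F$ be as in Lemma \ref{auxiliary}. For $a\geq0$, let $\mathcal M_a\subset\CC(W)\otimes R_D$ be the $\CC(W)$-span of the elements $\CD F$, where $\CD$ is a composition of at most $a$ derivations. If $\mathcal M_a=\mathcal M_{a+1}$, then $\mathcal M_a$ is stable under all the $\CD_l$. For dimension reasons, $\mathcal M:=\mathcal M_{\mu_D}$ is stable.

Choose a basis $F_1,\ldots,F_e$ of $\mathcal M$ among its given generators, and a minor of size $e$ of their coordinate matrix that is nonzero on $W$. This minor is small, so it does not vanish at $\zeta$, by Lemma \ref{germ}(2). Also $J(\zeta)\neq0$. Hence $F$ and all the $\partial_lF_a$ are linear combinations of $F_1,\ldots,F_e$ with coefficients regular at $\zeta$.

Near $\zeta$ in $W(\CC)$, let $Y_i$ and $Y_i'$ be the fundamental matrices of the pullbacks of \eqref{eq:system} by $\Lambda_i$ and $\Lambda_i'$ that equal the identity at $\zeta$. Put $\mathbf Z:=(Y_i'\,\mathbf z_i\,Y_i^{-1})_{1\leq i\leq3}$. The functions $F_a(\,\cdot\,,\mathbf Z)$ of the local coordinates $y$ satisfy a homogeneous linear differential system with holomorphic coefficients. They vanish at $\zeta$ by Lemma \ref{auxiliary}, and so they vanish identically. Thus $F(y,\mathbf Z(y))=0$ near $\zeta$.

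By analytic continuation, for every $y$ near $\ell(\xi)$ the function $F(y,\cdot)$ vanishes on a monodromy orbit in $\SL_2(\CC)^3$. This orbit is Zariski dense by the choice of numbering in \S\ref{section:relation}. Hence $F=0$, a contradiction.
\end{proof}

\section{Height bounds and applications}\label{section:heights}

We use two known estimates. Let $E$ and $E'$ be elliptic curves over $\Qb$ linked by an isogeny of degree $m$. Then, by \cite[Theorem 1.1]{pazuki},
\begin{equation}\label{eq:pazuki}
|h(j(E))-h(j(E'))|\leq10+12\log m.
\end{equation}
If the isogeny is cyclic and $E$ has no complex multiplication, then the isogeny has minimal degree. The Masser--W\"ustholz estimate, in the form of \cite[Th\'eor\`eme 1.4]{gr}, then gives
\begin{equation}\label{eq:mw}
m\leq c\,[\Q(j(E),j(E')):\Q]^3\max\{1,h(j(E))\}^2,
\end{equation}
with $c$ absolute.

\subsection{Distribution of the height among the cusps}

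Let $C$ be a generic curve defined over a number field $K$, and let $s=(j_1,j_2)\in C$ be an isogeny point of level $N$. Put $F:=K(s)$ and $d:=[F:\Q]$, and let $E/F$ have $j$-invariant $j_1$. Since $E$ has no complex multiplication, it has a unique cyclic subgroup $\Gamma$ of order $N$ with $j(E/\Gamma)=j_2$. So $\Gamma$ is defined over $F$. For $m\mid N$, let $j^{(m)}\in F$ be the $j$-invariant of the quotient of $E$ by the subgroup of $\Gamma$ of order $m$. For an embedding $\iota:F\to\CC_p$, put $L_\iota:=\log^+|\iota j_1|$.

\begin{lemma}\label{localheights}
For each $\iota$ there is a divisor $a_\iota$ of $N$ such that, for all $m\mid N$,
$$
\log^+|\iota j^{(m)}|=\frac{\gcd(a_\iota,m)^2}{m}L_\iota+\varepsilon_{\iota,m},
$$
where $\varepsilon_{\iota,m}=0$ if $p<\infty$ and $\varepsilon_{\iota,m}=O(m)$ if $p=\infty$.
\end{lemma}

\begin{proof}
If $p<\infty$ and $L_\iota=0$, all the $\iota j^{(m)}$ are integral and we take $a_\iota=1$. Otherwise write $E=\CC_p^\times/q^{\Z}$ over $\CC_p$. If $p=\infty$, we take $q=\exp(2\pi i\tau)$ with $\tau$ in the standard fundamental domain. Let $a_\iota$ be the order of $\Gamma\cap\mu_N$. The quotient by the subgroup of order $m$ is then $\CC_p^\times/q_m^{\Z}$, where
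$$
\log|q_m|=\frac{\gcd(a_\iota,m)^2}{m}\log|q|.
$$
This proves the lemma for $p<\infty$.

For $p=\infty$, write $q_m=\exp(2\pi i\tau_m)$. We have $L_\iota=2\pi\Imag\tau+O(1)$. If $\Imag\tau_m\geq1$, then likewise $\log^+|\iota j^{(m)}|=2\pi\Imag\tau_m+O(1)$. Otherwise $1/(2m)\leq\Imag\tau_m<1$. Every $\SL_2(\Z)$-translate of $\tau_m$ then has imaginary part at most $2m$, so both $\log^+|\iota j^{(m)}|$ and the main term are $O(m)$.
\end{proof}

Fix $M\mid N$. For $a\mid M$, set
$$
H_a:=\frac1d\sum_{\gcd(a_\iota,M)=a}L_\iota,
$$
where the sum runs over embeddings of $F$ into all the fields $\CC_p$.

\begin{lemma}\label{shares}
For every $a\mid M$ we have $H_a\geq M^{-2}h(j_1)-cM$, with $c$ absolute.
\end{lemma}

\begin{proof}
Lemma \ref{localheights} and \eqref{eq:pazuki} give, for $m\mid M$,
$$
\sum_{a\mid M}\gcd(a,m)^2H_a=m\,h(j_1)+O(m^2).
$$
Let $\phi$ be Euler's function, $\psi(e):=e\prod_{\ell\mid e}(1+\ell^{-1})$, and $J_2:=\phi\psi$. Then $\sum_{e\mid m}\phi(e)=m$, $\sum_{e\mid m}J_2(e)=m^2$, and $J_2(e)\geq e^2/2$. With $S_e:=\sum_{e\mid a\mid M}H_a$, the left-hand side above equals $\sum_{e\mid m}J_2(e)S_e$. M\"obius inversion gives
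$$
S_e=h(j_1)/\psi(e)+O(1)\qquad(e\mid M).
$$
A second inversion gives $H_a=w_a\,h(j_1)+O(M)$. Here $w_a$ is a product over the primes $\ell\mid M$. If $\ell^i$ exactly divides $a$, the factor at $\ell$ is $\psi(\ell^i)^{-1}-\psi(\ell^{i+1})^{-1}$ when $\ell^{i+1}\mid M$, and is $\psi(\ell^i)^{-1}$ otherwise. So $\psi(M)w_a$ is a positive integer, and $w_a\geq1/\psi(M)\geq M^{-2}$.
\end{proof}

\subsection{Proof of the height bounds}

\begin{proof}[Proof of Theorem \ref{mainheight}]
Let $f\in K[X_1,X_2]$ be an equation of $C$, of degree $D_C$. Let $S$ consist of $\infty$ and the primes $p$ above which some nonzero coefficient of $f$ is not a unit.

Let $(\infty,\alpha_1),\ldots,(\infty,\alpha_b)$ be the points with first coordinate $\infty$ on the closure of $C$ in $\mathbb P^1\times\mathbb P^1$. Choose $\beta_l\in\Qb\setminus\{1\}$ with $j(\beta_l)=\alpha_l$, taking $\beta_l=0$ if $\alpha_l=\infty$. Set
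$$
k:=D_C^2+|S|\,[K:\Q]\,b\,r(C).
$$

Let $s$, $N$ and $M$ be as in the theorem, and put $h:=\max\{1,h(j_1)\}$. Since $j_1$ is non-constant on $C$, we have $h(s)\leq ch$. We first show that
\begin{equation}\label{eq:intermediate}
h\leq(2dM\log2N)^{c}.
\end{equation}
We may assume that $h/M^3$ exceeds a large constant. Lemma \ref{shares} then gives $H_a\geq h/(2M^2)$ for every $a\mid M$.

Suppose that $p\notin S$ and $L_\iota>0$. In the equation $f(j_1,j_2)=0$, two distinct monomials must have the same absolute value under $\iota$. By Lemma \ref{localheights} with $m=N$, the number $a_\iota^2/N$ is then a quotient of two positive integers that are at most $D_C$. Thus $a_\iota$ takes at most $D_C^2$ values on these embeddings.

Consequently, for at least $k-D_C^2$ divisors $a$ of $M$, only embeddings with $p\in S$ contribute to $H_a$. There are $d|S|$ such embeddings in all. For each of these divisors we may therefore choose $\iota$ with $p\in S$, $\gcd(a_\iota,M)=a$, and
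$$
L_\iota\geq\frac{h}{2|S|M^2}.
$$
The chosen embeddings are distinct. At least $b\,r(C)$ of them have the same target $\CC_p$ and the same restriction to $K$. Extend this restriction to an embedding $\Qb\subset\CC_p$, fixed in advance for each of the finitely many possibilities. Since $F=K(s)$, we obtain $b\,r(C)$ distinct conjugates of $s$ over $K$ whose first coordinates have logarithmic absolute value at least $h/(2|S|M^2)$.

By the Puiseux expansions of $C$ at $j_1=\infty$ and of the inverse of $j(\lambda)$, each of these conjugates can be written as $(j(\lambda),j(\lambda'))$ with
$$
\max\{|\lambda|,|\lambda'-\beta_l|\}\leq\exp\bigl(-h/(cM^2)\bigr)
$$
for some $l$. At least $r(C)$ of them have the same $l$. The numbers $\lambda$ and $\lambda'$ have degree at most $6d$ and height at most $ch$. Proposition \ref{fewpoints} applies with $H=ch$ and $\Lambda=c'dM^2\log2N$, for a suitable constant $c'$. This proves \eqref{eq:intermediate}.

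Combining \eqref{eq:intermediate} with \eqref{eq:mw} gives $N\leq(2dM\log2N)^c$, and hence $N\leq(2dM)^{c}$ for a larger $c$. Substituting this in \eqref{eq:intermediate} bounds $h$ in the same way. The theorem follows, because $M\geq2$ and $d\leq[K:\Q]\,d(s)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mainorbits}]
Count the prime factors of $N$ with multiplicity. If there are fewer than $k$, then $N\leq P(N)^k$. Otherwise, the product $M$ of any $k$ of them has more than $k$ divisors and satisfies $M\leq P(N)^k$. Now apply Theorem \ref{mainheight}.
\end{proof}

\subsection{Applications to unlikely intersections}

Let $Z\subset Y(1)^n$ be as in Theorem \ref{mainfinite}. The following counting statement is due to Habegger and Pila \cite[\S5]{hp12}. We recall the argument, since they use it together with an asymmetry assumption that we do not make.

\begin{lemma}\label{counting}
For every $\epsilon>0$, the number of $s\in Z(\Qb)$ satisfying \eqref{eq:tworelations} with $N,N'\leq T$ is $O_\epsilon(T^\epsilon)$.
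\end{lemma}

\begin{proof}
Fix the indices $i_1,\ldots,i_4$, and assume that some point satisfies \eqref{eq:tworelations}. Let $\mathcal Z$ be the preimage of $Z$ in the $n$-th power of the standard fundamental domain. It is definable in $\R_{\rm an,exp}$ by \cite{ps}, and so is
$$
\mathcal X:=\{(g,g',\tau)\in\GL_2^+(\R)^2\times\mathcal Z:\ \tau_{i_2}=g\tau_{i_1},\ \tau_{i_4}=g'\tau_{i_3}\}.
$$
By \cite[Lemma 5.2]{hp12}, each point being counted lifts to a point of $\mathcal X$ at which $g$ and $g'$ are rational of multiplicative height $O(T^{10})$.

Suppose that the lemma fails. The semi-rational form of the Pila--Wilkie theorem \cite[Corollary 7.2]{hp16} then gives a continuous path in $\mathcal X$ whose $(g,g')$-component is semialgebraic and whose $\tau$-component is non-constant. The pairs $(g,g')$ on this path lie in a complex algebraic set of dimension at most one.

No two coordinates that are constant on $Z$ correspond to isogenous curves, since $Z$ lies in no proper special subvariety. So for fixed $(g,g')$, the equations of $\mathcal X$ express two distinct non-constant coordinates of $\tau$ in terms of the remaining coordinates. Eliminating the single parameter, we find that the non-constant coordinates of $\tau$ satisfy a nontrivial polynomial relation along the path, and hence along an analytic branch of the preimage of $Z$. This contradicts the description of monodromy at the beginning of Section \ref{section:independence}.
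\end{proof}

\begin{proof}[Proof of Theorem \ref{mainfinite}]
Let $s$ be as in the statement. If the coordinates $i_1$ and $i_2$ are both non-constant on $Z$, the closure of the corresponding projection of $Z$ is a generic curve, and Corollary \ref{mainorbits} gives $N\leq(2\,d(s))^c$. If one of them is constant, the same bound follows directly from \eqref{eq:mw}. We bound $N'$ in the same way.

Let $K$ be a number field of definition of $Z$. The conjugates of $s$ over $K$ satisfy \eqref{eq:tworelations} with the same $N$ and $N'$. Lemma \ref{counting} with $\epsilon=1/(2c)$ gives $d(s)=O(d(s)^{1/2})$. Hence $d(s)$ is bounded, and so are $N$ and $N'$. Each modular equation has only finitely many solutions on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainzp}]
Suppose that $\Phi_N(j_1,j_2)=0$ and that $j_1\in\Qb$ is not a singular modulus. As above, an elliptic curve over $\Q(j_1,j_2)$ with invariant $j_1$ has a cyclic subgroup of order $N$ defined over that field. It therefore has a rational isogeny of degree $p$ for every prime $p\mid N$. Hypothesis \ref{hypothesis} gives $P(N)\leq(2[\Q(j_1,j_2):\Q])^\kappa$.

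Part (1) now follows from Corollary \ref{mainorbits}. For part (2), let $Z$ be an irreducible curve over $\Qb$ lying in no proper special subvariety. Theorem \ref{mainfinite} shows that only finitely many of its points satisfy \eqref{eq:tworelations}. Any other point of $Z$ on a special subvariety of codimension at least two lies on such a subvariety with a constant coordinate. There are finitely many of these points by \cite[Theorem 2]{hp12}.
\end{proof}

\begin{thebibliography}{DOP25}

\bibitem[And89]{andre}
Y.~Andr\'e, \emph{$G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem[And92]{andremt}
Y.~Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992), 1--24.

\bibitem[BP11]{biluparent}
Yu.~Bilu and P.~Parent, Serre's uniformity problem in the split Cartan case, \emph{Ann. of Math.} 173 (2011), 569--584.

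\bibitem[Bom81]{bombg}
E.~Bombieri, On $G$-functions, in \emph{Recent progress in analytic number theory, Vol.~2}, Academic Press, 1981, 1--67.

\bibitem[Bom83]{bombdecomp}
E.~Bombieri, On Weil's ``th\'eor\`eme de d\'ecomposition'', \emph{Amer. J. Math.} 105 (1983), 295--308.

\bibitem[CZ02]{cz}
P.~Corvaja and U.~Zannier, Some new applications of the subspace theorem, \emph{Compositio Math.} 131 (2002), 319--340.

\bibitem[DO25]{daworr}
C.~Daw and M.~Orr, Zilber--Pink in a product of modular curves assuming multiplicative degeneration, \emph{Duke Math. J.} 174 (2025), 2877--2926.

\bibitem[DOP25]{dop}
C.~Daw, M.~Orr and G.~Papas, Some new cases of Zilber--Pink in $Y(1)^3$, arXiv:2510.09603.

\bibitem[FS18]{fs}
J.~Freitag and T.~Scanlon, Strong minimality and the $j$-function, \emph{J. Eur. Math. Soc.} 20 (2018), 119--136.

\bibitem[GR14]{gr}
\'E.~Gaudron and G.~R\'emond, Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies, \emph{Comment. Math. Helv.} 89 (2014), 343--403.

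\bibitem[HP12]{hp12}
P.~Habegger and J.~Pila, Some unlikely intersections beyond Andr\'e--Oort, \emph{Compositio Math.} 148 (2012), 1--27.

\bibitem[HP16]{hp16}
P.~Habegger and J.~Pila, O-minimality and certain atypical intersections, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016), 813--858.

\bibitem[Kat73]{katz}
N.~M.~Katz, $p$-adic properties of modular schemes and modular forms, in \emph{Modular functions of one variable III}, Lecture Notes in Math. 350, Springer, 1973, 69--190.

\bibitem[Pap24]{papasbeyond}
G.~Papas, Zilber--Pink in $Y(1)^n$: Beyond multiplicative degeneration, arXiv:2402.09487.

\bibitem[Pap26]{papas3}
G.~Papas, The Zilber--Pink conjecture for curves in $Y(1)^3$, arXiv:2611.39180.

\bibitem[Paz19]{pazuki}
F.~Pazuki, Modular invariants and isogenies, \emph{Int. J. Number Theory} 15 (2019), 569--584.

\bibitem[PS04]{ps}
Y.~Peterzil and S.~Starchenko, Uniform definability of the Weierstrass $\wp$ functions and generalized tori of dimension one, \emph{Selecta Math.} 10 (2004), 525--550.

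\bibitem[Tur26]{turcas}
G.~C.~Turcas, On Serre's uniformity question and the Bombieri--Lang conjecture, arXiv:2612.13015.

\bibitem[V\'el71]{velu}
J.~V\'elu, Isog\'enies entre courbes elliptiques, \emph{C. R. Acad. Sci. Paris S\'er. A} 273 (1971), 238--241.

\bibitem[Wir71]{wirsing}
E.~Wirsing, On approximations of algebraic numbers by algebraic numbers of bounded degree, \emph{Proc. Sympos. Pure Math.} 20, Amer. Math. Soc., 1971, 213--247.

\end{thebibliography}

\end{document}
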